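\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Analyticity of the moving interface]
{Analyticity of the moving interface in\\ the $p$-Gauss curvature flow with flat side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $p$-Gauss curvature flow, $p>\frac1n$, starting from an arbitrary convex body in $\R^{n+1}$ with a flat side. We prove that the boundary of the flat side is real analytic, with positive principal curvatures, at every point which does not lie on its initial position, and we determine the form of the hypersurface near such points. Earlier smoothness results required regular and non-degenerate initial data. The remaining points cannot be included, since any convex body in $\R^n$ occurs as a flat side which stays at rest for a positive time.
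\end{abstract}

\maketitle

\section{Introduction}

Let $\K_0\subset\R^{n+1}$, $n\ge2$, be a convex body with boundary $\M_0$. The $p$-Gauss curvature flow moves $\M_0$ by
\begin{equation}\label{flow}
\p_tX=-K^p\nu ,
\end{equation}
where $K$ is the Gauss curvature and $\nu$ the outer unit normal. The case $p=1$ is Firey's model of a wearing stone \cite{F}. Smooth uniformly convex hypersurfaces remain smooth until they contract to a point \cite{T,C85}. For an arbitrary convex body, Andrews \cite{A00} constructed a unique generalized solution $\M_t=\p\K_t$, $0\le t<T$. This is the solution studied here.

We assume throughout that $p>\frac1n$, and write $\sigma=n-\frac1p>0$. In this range a flat side of $\M_0$ survives for some time \cite{H,A00}. Let it lie in $\{y_{n+1}=0\}$, with $\K_0\subset\{y_{n+1}\ge0\}$, and put
$$F_t=\{y\in\R^n\ |\ (y,0)\in\K_t\},\qquad \Gamma_t=\p F_t,\qquad T^*=\sup\{t<T\ |\ \inte F_t\ne\emptyset\}.$$
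We call $\Gamma_t$ the interface. The lower part of $\M_t$ is the graph of
$$v(y,t)=\inf\{y_{n+1}\ |\ (y,y_{n+1})\in\K_t\}\in[0,+\infty].$$

The smoothness of $\Gamma_t$ has been studied under the following conditions on $v_0=v(\cdot,0)$ and on the pressure $g=v^{\sigma/(\sigma+1)}$.
\begin{itemize}
\item[(I1)] The curvatures of $\Gamma_0$ and of the nearby level sets of $v_0$ lie between two positive constants.
\item[(I2)] So does $|Dg(\cdot,0)|$ on $\Gamma_0$.
\item[(I3)] Outside $F_0$, $\M_0$ is smooth and locally uniformly convex, and $g(\cdot,0)$ belongs to a weighted $C^{2+\alpha}$ space up to $\Gamma_0$.
\end{itemize}
Under conditions of this kind, smoothness for a short time is due to Daskalopoulos and Hamilton \cite{DH}; see also \cite{CW}. Smoothness until $T^*$ was proved for $n=2$ in \cite{DL} ($p=1$) and \cite{KLR} ($\frac12<p\le1$). Huang, Wang and Zhou \cite{HWZ1} proved it for all $n$ and all $p>\frac1n$, and in \cite{HWZ2} they found the optimal regularity of $g$ under the same conditions. These theorems propagate a structure which is present at $t=0$. For general data, Daskalopoulos and Savin \cite{DS} proved that the hypersurface is $C^{1,\alpha}$ wherever it has separated from $\M_0$.

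We show that the flow creates this structure by itself. A point of $\Gamma_t\setminus\Gamma_0$ will be called a \emph{moving point}.

\begin{theorem}\label{A}
Let $p>\frac1n$ and let $\K_0$ be any convex body with a flat side. Let $0<t_0<T^*$ and $y_0\in\Gamma_{t_0}\setminus\Gamma_0$. Then the following hold in a neighbourhood of $(y_0,t_0)$.
\begin{itemize}
\item[(i)] $\Gamma_t$ is a real analytic hypersurface with positive principal curvatures. It depends smoothly on $t$ and moves with positive speed.
\item[(ii)] There is a positive $C^\infty$ function $G$, defined near $(y_0,t_0,0)$, such that
\begin{equation}\label{form}
v(y,t)=d^{1+\frac1\sigma}\,G\big(y,t,d^{\frac2\sigma}\big),\qquad d=\dist(y,F_t).
\end{equation}
\item[(iii)] If $\M_{t_1}\cap\M_0\subset\inte F_0\times\{0\}$ for some $t_1<t_0$, then $\bigcup_t\Gamma_t\times\{t\}$ is real analytic in space and time.
\end{itemize}
\end{theorem}

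In (i) and (ii), $\M_0$ may have edges, vertices and other flat sides adjacent to $F_0$, and other parts of $\Gamma_{t_0}$ may still be at rest. By \eqref{form}, $g$ is $C^1$ up to the interface with non-zero gradient. It is smooth up to the interface if $\frac2\sigma$ is an integer, in agreement with \cite{HWZ2}. We do not know whether the extra assumption in (iii) can be dropped.

The next result describes when the interface starts to move. Let $d_0=\dist(\cdot,F_0)$.

\begin{theorem}\label{B}
Let $y_0\in\Gamma_0$.
\begin{itemize}
\item[(i)] If $y_0$ lies on the boundary of a ball containing $F_0$, and $v_0/d_0^{(n+1)/\sigma}\to\infty$ as $d_0\to0^+$, then $y_0\notin F_t$ for all $t>0$. The same holds without the ball if $\sigma<2$ and $v_0/d_0^{2/\sigma}\to\infty$.
\item[(ii)] If $y_0$ lies on the boundary of a ball contained in $F_0$, and $v_0\le Cd_0^{(n+1)/\sigma}$ near $y_0$, then $y_0\in\Gamma_t$ for small $t$.
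\item[(iii)] If $v_0\le Cd_0^{2n/\sigma}$ in a neighbourhood of $F_0$, then $F_t=F_0$ for small $t$.
\end{itemize}
\end{theorem}

Part (iii) applies to $\K_0=\{d_0(y)^{2n/\sigma}\le y_{n+1}\le1\}$ for any convex body $F_0\subset\R^n$. Hence the condition $y_0\notin\Gamma_0$ cannot be removed from Theorem \ref{A}. The proof of Theorem \ref{B} uses only barriers, close to those of \cite[Section 4]{DS}; for waiting times when $p=1$ see also \cite{CEI}.

\begin{corollary}\label{C}
In each of the following cases, the whole interface $\Gamma_t$ is real analytic and uniformly convex for all $t\in(0,T^*)$.
\begin{itemize}
\item[(a)] Each point of $\Gamma_0$ lies on the boundary of a ball containing $F_0$, and $v_0/d_0^{(n+1)/\sigma}\to\infty$ as $d_0\to0^+$.
\item[(b)] $\K_0$ is a polytope, $F_0$ is any of its facets, and $(n-2)p<1$.
\end{itemize}
Under {\rm(I1)--(I3)}, the interface is real analytic in space and time for $0<t<T^*$.
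\end{corollary}

Conditions (I1) and (I2) give $v_0\approx d_0^{(\sigma+1)/\sigma}$, and $\sigma<n$. So (a) contains the main theorem of \cite{HWZ1}, and the exponent in (a) is sharp by Theorem \ref{B}(ii). Case (b) includes every convex polyhedron in Firey's model.

Theorem \ref{A} may be compared with the regularity of the interface of the porous medium equation for large times \cite{CVW,Ko}, and with the theory of the Monge--Amp\`ere obstacle problem \cite{S,HTW,JTX}.

We prove it by studying the support function $h$ of $\K_t$ in the chart
$$\zeta(\xi,r,t)=h\big((\xi,1,-r),t\big),\qquad \xi\in\R^{n-1},\ r\in\R ,$$
where the interface corresponds to $r=+\infty$. The key estimate is
\begin{equation}\label{key0}
\zeta_{rr}\lesssim r^{-2-\sigma}.
\end{equation}
Its counterpart in \cite{HWZ1} comes from a global maximum principle, and is inherited from $t=0$. Here \eqref{key0} is an interior estimate. In our chart it is a bound for a pure second derivative in a fixed direction, so Pogorelov's method applies. To localize it, we use a cut-off function of the position on $\M_t$ rather than of the normal. The errors from such a cut-off involve only the radii of curvature, which can be bounded beforehand.

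Section \ref{s2} contains the bounds for the speed and the radii of curvature, and Section \ref{s3} the proof of \eqref{key0}. In Section \ref{s4} we obtain a $C^{2+\alpha}$ estimate, with no blow-up argument. Theorem \ref{A} is proved in Section \ref{s5}, and Theorem \ref{B} and Corollary \ref{C} in Section \ref{s6}.

\medskip
\noindent{\bf Notation.} We put
$$q=\frac1p,\qquad k=\sigma+2=n+2-q,\qquad b=\frac k\sigma>1 .$$
We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the point and of the auxiliary parameters, and $A\approx B$ if also $B\lesssim A$. The norms of $L^\infty$ and of the parabolic H\"older spaces $C^\alpha$, $C^{2+\alpha}$ are denoted by $\|\cdot\|_0$, $\|\cdot\|_\alpha$, $\|\cdot\|_{2+\alpha}$.

\section{Estimates for the speed and the radii of curvature}\label{s2}

Let $h(z,t)=\max\{Y\cdot z\ |\ Y\in\K_t\}$, $z\in\R^{n+1}$. For a smooth solution, \eqref{flow} means that $h_t=-K^p$ on $\mathbb S^n$. Equivalently, in any orthonormal coordinates, $U(x,t)=h((x,1),t)$ satisfies
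\begin{equation}\label{MA}
q\log(-U_t)+\log\det D^2U=-k\log R,\qquad R=\sqrt{1+|x|^2}.
\end{equation}
For $t<T$ the sets $\K_t$ have interior points and decrease continuously. If smooth uniformly convex bodies converge to $\K_0$, the support functions of their flows converge to $h$, uniformly on $\mathbb S^n\times[0,t_2]$ for each $t_2<T$ \cite{A00}.

\begin{lemma}\label{speed}
$h(z,t)$ is a concave function of $t^{1/(np+1)}$. For $0<t<t_2<T$, wherever $h_t$ exists,
\begin{equation}\label{harnack}
\frac{h(z,0)-h(z,t)}{(np+1)\,t}\le-h_t(z,t)\le\frac{t_2}{t}\cdot\frac{h(z,t)-h(z,t_2)}{t_2-t}.
\end{equation}
\end{lemma}

\begin{proof}
The Harnack inequality \cite{C91,A94} states that for smooth uniformly convex solutions, $t^{np/(np+1)}K^p$ is non-decreasing in $t$ when the normal is fixed. This is the asserted concavity, and it passes to the limit. Integrating the monotonicity over $(0,t)$ and over $(t,t_2)$ gives \eqref{harnack}.
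\end{proof}

The linearized operator of \eqref{MA} is $L=\frac q{U_t}\p_t+U^{ij}\p_{ij}$, where $(U^{ij})=(D^2U)^{-1}$. For a constant vector $e$,
\begin{equation}\label{L1}
LU=n+q,\qquad LU_e=-k(\log R)_e .
\end{equation}
At a given point, take a basis $E_1,\dots,E_n$ with $E_n=e$ in which $D^2U$ is diagonal, and let subscripts denote derivatives along these vectors. Differentiating \eqref{MA} twice gives
$$LU_{nn}=q\frac{U_{tn}^2}{U_t^2}+\sum_{i,j}U^{ii}U^{jj}U_{ijn}^2-k(\log R)_{nn}.$$
We discard the first term and the terms with $i,j<n$, and obtain
\begin{equation}\label{L2}
L\log U_{nn}\ge\sum_{i<n}U^{ii}\big((\log U_{nn})_i\big)^2-k\,U^{nn}(\log R)_{nn}.
\end{equation}

The next lemma is a form of the parabolic Pogorelov estimate \cite{GH}. The use of such an estimate at a conical singularity goes back to \cite{S}.

\begin{lemma}\label{radii}
On the open set $\mathcal R=\{(z,t)\ |\ 0<t<T,\ h(z,t)<h(z,0)\}$, the function $h$ is smooth and \eqref{MA} holds. For $t\le t_2<T$,
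\begin{equation}\label{pog}
\big(h(z,0)-h(z,t)\big)\,D^2h(z,t)\le C\,I\quad\text{in }\mathcal R,
\end{equation}
where $C$ depends only on $n$, $p$, the diameter of $\K_0$ and the inradius of $\K_{t_2}$.
\end{lemma}

\begin{proof}
Suppose first that the solution is smooth and uniformly convex. Given $(\bar z,\bar t)\in\mathcal R$ with $\bar t\le t_2$, take $P\in\K_0$ with $P\cdot\bar z=h(\bar z,0)$. Choose coordinates, for this proof only, such that $B_a(0)\subset\K_{t_2}$, where $a$ is the inradius, and $P=|P|e_{n+1}$. Then $\bar z$ is a positive multiple of some $(\bar x,1)$.

Let $\eta=|P|-U$. Then $\eta\le0$ at $t=0$. Since $U\ge aR$, the quantities $\eta$, $R$ and $|DU|$ are bounded on $\{\eta>0,\ t\le t_2\}$. For a unit vector $e$, consider a maximum point in this set of
$$W=\log\eta+\log U_{ee}+\tfrac12U_e^2 .$$
In the basis above, $W_i=0$ gives $\eta_i/\eta=-(\log U_{nn})_i$ for $i<n$. Hence, by \eqref{L1} and \eqref{L2},
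$$0\ge LW\ge U_{nn}-\frac{n+q}\eta-\frac{U_n^2}{\eta^2U_{nn}}-k\frac{(\log R)_{nn}}{U_{nn}}-kU_n(\log R)_n .$$
Thus $\eta U_{nn}\le C$ at this point, and so $\eta D^2U\le CI$ in the whole set. As $D^2h(z)z=0$ and $R$ is bounded, \eqref{pog} follows at $(\bar z,\bar t)$.

In general, apply \eqref{harnack} and \eqref{pog} to the smooth approximations. Near a point of $\mathcal R$ they give $-U_t\approx1$ and $D^2U\lesssim I$, so $D^2U\approx I$ by \eqref{MA}. The equation $U_t=-(R^k\det D^2U)^{-p}$ is then uniformly parabolic and concave. The Evans--Krylov and Schauder estimates \cite{Kr} bound all derivatives locally, and we pass to the limit.
\end{proof}

\section{Growth estimates at a moving point}\label{s3}

Let $(y_0,t_0)$ be as in Theorem \ref{A}, so that $y_0\in\inte F_0$. Fix $t_2\in(t_0,T^*)$. After a translation and a rotation of $\R^n$, we have $0\in\inte F_{t_2}$ and $y_0=\lambda e_n$ with $\lambda>0$. Let $Y_0=(y_0,0)$ and $B_a^+=\{|Y|\le a,\ Y_{n+1}\ge0\}$. By convexity there is $a>0$ such that
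$$B^+_{2a}\subset\K_{t_2},\qquad Y_0+B_{2a}^+\subset\K_0,\qquad 2a\le\min\{t_0,t_2-t_0\}.$$

For $x=(\xi,r)\in\R^{n-1}\times\R$, put $z=(\xi,1,-r)$ and $\zeta(x,t)=h(z,t)$. Let $\Sigma$ be the closed set of those $(x,t)$ for which $z$ is an outer normal of $\K_t$ at some point $Y$ with
$$|Y-Y_0|^2+(t-t_0)^2\le a^2 .$$

\begin{lemma}\label{basic}
The function $\zeta$ is smooth and solves \eqref{MA} near $\Sigma$. On $\Sigma$,
\begin{equation}\label{b1}
|\xi|\lesssim1,\quad -r\lesssim1,\quad -\zeta_t\approx1,\quad D^2_\xi\zeta\lesssim I,\quad (1+r^2)\zeta_{rr}\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $h(z,t)=Y\cdot z$, $Y+B_a^+\subset\K_0$ and $Y-Y_0+B_a^+\subset\K_{t_2}$. Therefore, with $r^-=\max\{-r,0\}$,
$$h(z,0)-h(z,t)\ge a,\qquad 0\le h(z,t)-h(z,t_2)\le\lambda-a\,|(\xi,1,r^-)| .$$
This bounds $|\xi|$ and $r^-$. Lemmas \ref{speed} and \ref{radii} give the smoothness, $-\zeta_t\approx1$ and $D^2h(z,t)\lesssim I$. Finally, $D^2h(z)z=0$ shows that $r^2\zeta_{rr}$ equals the second derivative of $h$ along $(\xi,1,0)$.
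\end{proof}

On $\Sigma$ the contact point is thus unique, and is given by
\begin{equation}\label{Y}
Y=(D_\xi\zeta,\ \zeta-x\cdot D\zeta,\ -\zeta_r).
\end{equation}
Our cut-off function is
$$\chi=a^2-|Y-Y_0|^2-(t-t_0)^2 .$$
It is smooth near $\Sigma$ and vanishes on $\p\Sigma$. Write $|\nabla w|^2=\zeta^{ij}w_iw_j$. Then $|\nabla\zeta_e|^2=\zeta_{ee}$ and $|\nabla(\zeta-x\cdot D\zeta)|^2=x_ix_j\zeta_{ij}$, and both are bounded by \eqref{b1}. By \eqref{L1}, $L\zeta_e$ is bounded, and so is $L(\zeta-x\cdot D\zeta)=q-n+k\,x\cdot D\log R$. Hence
\begin{equation}\label{chi}
|\nabla\chi|^2+|L\chi|\lesssim1\quad\text{on }\Sigma .
\end{equation}

\begin{lemma}\label{key}
$\chi^{2(n-1)}R^k\zeta_{rr}\lesssim1$ on $\Sigma$.
\end{lemma}

\begin{proof}
We first modify the weight $R^k$ at infinity. For $\eps\in(0,1)$ and $\delta=\frac1{6k}$, let
$$\Psi=k\log R-\Theta,\qquad \Theta=\frac{k-3/2}\delta\,\log(1+\eps R^\delta).$$
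With primes denoting derivatives in $R$, the function $\kappa=R\Theta'$ satisfies $0\le\kappa\le k-\frac32$ and $0\le R\kappa'\le\delta\kappa$. It follows that $\Psi'=(k-\kappa)/R>0$ and
$$R^2\Psi''\ge-(k-\kappa)-\tfrac16\ge-\tfrac34(k-\kappa)^2 .$$
Since $R$ is a convex function of $x$, we obtain
\begin{equation}\label{w1}
\Psi_{ee}\ge-\tfrac34\Psi_e^2\quad\text{for every vector }e .
\end{equation}
We also have
\begin{equation}\label{w2}
R^4\Theta_{rr}=(R\kappa'-\kappa)r^2+\kappa(1+|\xi|^2)\le0\quad\text{if }r^2\ge2(1+|\xi|^2).
\end{equation}

Let $N=2(n-1)$, fix $A\in(0,1)$ with $12A|\xi|^2\le1$ on $\Sigma$, and consider
$$W=\log\zeta_{rr}+\Psi+\tfrac A2|\xi|^2+N\log\chi\quad\text{in }\{\chi>0\}.$$
By \eqref{b1}, $e^W\le C_\eps R^{-1/2}$. So $W$ attains its maximum at an interior point. It suffices to bound $W$ there independently of $\eps$. If $r^2<2(1+|\xi|^2)$ at this point, the bound follows from \eqref{b1}, so we may assume that \eqref{w2} applies.

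After rotating $\xi$, we can choose $E_n=\p_r$ and $E_i=\p_{\xi_i}+c_i\p_r$, $i<n$, so that $D^2\zeta$ is diagonal at the point. This basis has determinant one. For $i<n$, the equation $W_i=0$, the inequality $(\alpha+\beta)^2\ge\frac34\alpha^2-3\beta^2$, and \eqref{w1} give
$$\big((\log\zeta_{nn})_i\big)^2+\Psi_{ii}
=\Big(\Psi_i+A\xi_i+N\frac{\chi_i}\chi\Big)^2+\Psi_{ii}
\ge-\frac A2-6N^2\frac{\chi_i^2}{\chi^2}.$$
In the direction $E_n$ we have $\Psi_{nn}-k(\log R)_{nn}=-\Theta_{rr}\ge0$. Moreover $L(\frac12|\xi|^2)=\sum_{i<n}\zeta^{ii}$. Combining these facts with \eqref{L2} and \eqref{chi}, we find
$$0\ge LW\ge\frac A2\sum_{i<n}\zeta^{ii}-\frac C{\chi^2}.$$
On the other hand, by \eqref{MA} and \eqref{b1},
$$\prod_{i<n}\zeta^{ii}=\frac{\zeta_{rr}}{\det D^2\zeta}=(-\zeta_t)^qR^k\zeta_{rr}\approx R^k\zeta_{rr}.$$
Hence $\chi^NR^k\zeta_{rr}\lesssim1$ at the maximum point. As $\Theta\ge0$, we get $W\le C$ everywhere. Now let $\eps\to0$.
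\end{proof}

As $r\to\infty$, $\zeta(\xi,r,t)$ decreases to
$$\varphi(\xi,t)=\max\{y\cdot(\xi,1)\ |\ y\in F_t\}.$$
By Lemma \ref{speed}, $\varphi$ is concave in $t^{1/(np+1)}$. Being Lipschitz in $\xi$, it is continuous for $0<t<T^*$. Every outer normal of $F_{t_0}$ at $y_0$ has positive $n$-th component, because $0\in\inte F_{t_0}$. Let $(\xi_0,1)$ be such a normal.

\begin{lemma}\label{nbhd}
If $(\xi,t)$ is close to $(\xi_0,t_0)$ and $r$ is large, then $(\xi,r,t)\in\Sigma$ and $\chi\ge a^2/2$.
\end{lemma}

\begin{proof}
Since $y_0\in\inte F_0$, we have $\varphi(\xi_0,t_0)<\varphi(\xi_0,0)$. By monotonicity in $r$, the difference $\zeta(\xi,r,0)-\zeta(\xi,r,t_0)$ has a positive lower bound for $\xi$ near $\xi_0$ and $r$ large. Then \eqref{pog} shows that $\varphi(\cdot,t_0)$ is $C^{1,1}$ near $\xi_0$. So $y_0$ is the only point of $F_{t_0}$ with normal $(\xi_0,1)$.

Let $(\xi,r,t)\to(\xi_0,\infty,t_0)$. The corresponding contact points $Y=(y,y_{n+1})$ satisfy $y\cdot(\xi,1)-ry_{n+1}\ge\varphi(\xi,t)$. Hence any limit of them lies in $F_{t_0}\times\{0\}$ and has normal $(\xi_0,1)$ there. It follows that $Y\to Y_0$.
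\end{proof}

As in \cite{HTW,HWZ1}, we replace $r$ by the variable
$$s=\tfrac2\sigma\,r^{-\sigma/2}.$$
From now on $\zeta$ is a function of $(\xi,s,t)$, and the index $n$ refers to $s$. We have
$$\zeta_r=-r^{-k/2}\zeta_s,\qquad \zeta_{rr}=r^{-k}(\zeta_{ss}+b\,\omega),\qquad\text{where }\ \omega=\frac{\zeta_s}s .$$
Equation \eqref{MA} becomes
\begin{equation}\label{eq}
q\log(-\zeta_t)+\log\det M=f,\qquad
M=\begin{pmatrix}D^2_\xi\zeta&D_\xi\zeta_s\\ (D_\xi\zeta_s)^T&\zeta_{ss}+b\,\omega\end{pmatrix},
\end{equation}
with $f=-\frac k2\log\big(1+(1+|\xi|^2)(\sigma s/2)^{4/\sigma}\big)$.

\begin{corollary}\label{unif}
For $s>0$ and $(\xi,s,t)$ near $(\xi_0,0,t_0)$, we have $-\zeta_t\approx1$, $M\approx I$ and $\omega\approx1$.
\end{corollary}

\begin{proof}
The matrix $M$ is positive definite. Its diagonal entries are bounded by Lemmas \ref{basic}--\ref{nbhd}, and $\det M\approx1$. Thus $M\approx I$, and in particular $\zeta_{rr}\approx r^{-k}$. Since $\zeta_r\to0$ as $r\to\infty$, integration gives $-\zeta_r\approx r^{1-k}$, that is, $\omega\approx1$.
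\end{proof}

\section{H\"older estimates for $\zeta_t$ and $D^2\zeta$}\label{s4}

We extend $\zeta$, $\omega$ and $f$ evenly in $s$. By Corollary \ref{unif}, $\zeta_s=0$ on $\{s=0\}$, the weak derivatives $\zeta_t$ and $D^2\zeta$ are bounded, and \eqref{eq} holds for $s\ne0$. All statements in this section refer to a neighbourhood of $(\xi_0,0,t_0)$.

We first prove that $\omega$ is H\"older continuous and then treat it as a coefficient. This order of argument was used for the blow-up equation in \cite[Section 4]{HWZ1}. Here we apply it to \eqref{eq} itself.

\begin{lemma}\label{omega}
$\omega\in C^\alpha$ for some $\alpha\in(0,1)$.
\end{lemma}

\begin{proof}
Let $0<s<1$ and $(M^{ij})=M^{-1}$. Differentiate \eqref{eq} in $s$, substitute $\zeta_s=s\omega$, and divide by $s$. The result is
$$\widehat\cL\omega:=\frac q{\zeta_t}\omega_t+M^{ij}\omega_{ij}+(b+2)M^{nn}\frac{\omega_s}s
=\frac{f_s}s-\frac2s\sum_{i<n}M^{in}\omega_i .$$
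For $i<n$ we have $M_{in}=s\omega_i$, and so $|M^{in}|\lesssim s|D_\xi\omega|$. With $\gamma=\min\{1,4/\sigma\}$, it follows that
$$|\widehat\cL\omega|\lesssim|D\omega|^2+s^{\gamma-2}.$$
Also $\widehat\cL s^\gamma\gtrsim s^{\gamma-2}$ and $\widehat\cL\log s>0$. Choosing first $A$ and then $B$ large, we see that the bounded functions
$$w_\pm=e^{\pm A\omega}+Bs^\gamma$$
satisfy $\widehat\cL w_\pm\ge0$.

Now put $s=|X|$ with $X\in\R^2$, and regard all functions as functions of $(\xi,X,t)$. In the polar frame, the Hessian of $w$ in $(\xi,X)$ has the two diagonal blocks $D^2_{\xi,s}w$ and $w_s/s$. So, away from the axis $\{X=0\}$, $\widehat\cL$ becomes a uniformly parabolic operator with no first order terms in space.

Let $\mathcal Q$ be a parabolic cylinder of radius $\varrho$ in these variables. Let $w=w_\pm$, and let $\overline w,\underline w$ be its supremum and infimum on $\mathcal Q$. For $\eps>0$ the function
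$$\overline w-\max\{w+\eps\log s,\ \underline w\}$$
is constant near the axis. It is therefore a continuous non-negative viscosity supersolution of a Pucci equation in all of $\mathcal Q$. We apply the weak Harnack inequality \cite{W} to it and let $\eps\to0$. For a universal $\eps_0>0$, this gives
$$\Big(\frac1{|\mathcal Q^-|}\int_{\mathcal Q^-}(\overline w-w)^{\eps_0}\Big)^{1/\eps_0}\lesssim\inf_{\mathcal Q^+}(\overline w-w).$$
Here $\mathcal Q^+$ is the cylinder of radius $\varrho/4$ with the same top centre, and $\mathcal Q^-\subset\mathcal Q$ is an earlier translate of it.

Up to errors $O(\varrho^\gamma)$, the functions $\overline w_+-w_+$ and $\overline w_--w_-$ are comparable to $\sup_{\mathcal Q}\omega-\omega$ and $\omega-\inf_{\mathcal Q}\omega$, respectively. Adding the two inequalities, we obtain
$$\osc_{\mathcal Q^+}\omega\le(1-c)\osc_{\mathcal Q}\omega+C\varrho^\gamma$$
with $c>0$ independent of $\mathcal Q$. The lemma follows by iteration.
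\end{proof}

\begin{lemma}\label{c2a}
$\zeta\in C^{2+\alpha}$ for some $\alpha\in(0,1)$.
\end{lemma}

\begin{proof}
The function $-(\det M)^{-p}$ is concave on positive matrices. Let $\mathcal G$ be the infimum of its tangent affine functions at the points of a set $\{C^{-1}I\le M\le CI\}$ which contains the range of $M$. Then $\mathcal G$ is concave and uniformly elliptic on all symmetric matrices, and
$$\zeta_t=e^{pf}\,\mathcal G\big(D^2\zeta+b\,\omega\,e_n\otimes e_n\big)$$
almost everywhere. Since $\zeta\in W^{2,1}_\infty$, this also holds in the viscosity sense. The coefficients $f$ and $\omega$ are H\"older continuous. Viscosity solutions of concave uniformly parabolic equations with H\"older continuous coefficients are locally $C^{2+\alpha}$ for small $\alpha$ \cite{W}.
\end{proof}

\section{Higher regularity and analyticity}\label{s5}

\subsection{The linearized equation}
Fix $\alpha<\min\{1,4/\sigma\}$ as in Lemma \ref{c2a}. For $w$ even in $s$, put $\bD w=(w_t,D^2w,w_s/s)$. The identity $w_s/s=\int_0^1w_{ss}(\xi,\lambda s,t)\,d\lambda$ shows that $\|\bD w\|_\alpha\lesssim\|w\|_{2+\alpha}$. Equation \eqref{eq} has the form $\mathcal F(\bD\zeta)=f$ with $\mathcal F$ real analytic. Its linearization
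$$\cL w=\mathcal F'(\bD\zeta)\bD w=\frac q{\zeta_t}w_t+M^{ij}w_{ij}+bM^{nn}\frac{w_s}s$$
has coefficients $q/\zeta_t$ and $M^{ij}$ in $C^\alpha$, and $M^{in}=0$ on $\{s=0\}$ for $i<n$.

\begin{lemma}\label{schauder}
Let $Q'\Subset Q$ be small cylinders centred at $(\xi_0,0,t_0)$. For even $w\in C^{2+\alpha}(\overline Q)$,
\begin{equation}\label{sch}
\|w\|_{2+\alpha;Q'}\le C\big(\|\cL w\|_{\alpha;Q}+\|w\|_{0;Q}\big).
\end{equation}
\end{lemma}

\begin{proof}
For the operator $-\p_t+\Delta+bs^{-1}\p_s=-\p_t+s^{-b}\operatorname{div}(s^bD\,\cdot\,)$, this is the Schauder estimate of \cite[Theorem 1.1]{AFV}, which holds for all $b>-1$ under the condition $s^bw_s=0$ on $\{s=0\}$. If we freeze $\zeta_t$ and $M^{ij}$ at a point of $\{s=0\}$, then $\cL$ takes this form after a linear change of $\xi$ and dilations of $s$ and $t$. Since $\|\bD w\|_\alpha\lesssim\|w\|_{2+\alpha}$, the error is absorbed for functions with small support. Away from $\{s=0\}$ the classical estimate applies. The usual cut-off and interpolation argument gives \eqref{sch}.
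\end{proof}

The constant depends only on the cylinders, $n$, $b$, $\alpha$, and the ellipticity and H\"older bounds. So \eqref{sch} also holds for the averaged operators which arise from difference quotients of \eqref{eq} in $\xi$ and $t$. By induction,
\begin{equation}\label{tang}
\p_{\xi,t}^\beta\zeta\in C^{2+\alpha}\quad\text{near }(\xi_0,0,t_0),\ \text{for every multi-index }\beta .
\end{equation}
In particular, $\varphi=\zeta|_{s=0}$ is smooth.

\subsection{Analyticity}
We use Kato's method of powers of a cut-off function \cite{Ka}; see also \cite{Bl}. We also use the fact that a smooth function is real analytic if its pure derivatives in each coordinate direction satisfy $|\p^j\varphi|\le C^{j+1}j!$ locally uniformly \cite{Br}.

\begin{lemma}\label{anal}
Near $(\xi_0,t_0)$, $\varphi$ is real analytic in $\xi$. Under the assumption of Theorem \ref{A}{\rm(iii)}, it is real analytic in $(\xi,t)$.
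\end{lemma}

\begin{proof}
Let $\p=\p_{\xi_i}$. Let $\eta\in C_c^\infty(Q')$ be even in $s$ and equal to $1$ near $(\xi_0,0,t_0)$. Put
$$w_j=\eta^j\p^j\zeta,\qquad m_j=\frac1{j!}\|\eta^j\p^j\bD\zeta\|_\alpha .$$
For $j\ge2$, the components of $D\p^j\zeta$ are components of $\p^{j-1}\bD\zeta$, and $\p^j\zeta$ is a component of $\p^{j-2}\bD\zeta$. Since $\eta_s/s$ is smooth, Leibniz' rule gives
\begin{equation}\label{comm}
\|\bD w_j-\eta^j\p^j\bD\zeta\|_\alpha+\|w_j\|_0\le Cj!\,(m_{j-1}+m_{j-2}).
\end{equation}
Here and below $C$ is independent of $j$. By Fa\`a di Bruno's formula,
$$\frac{\cL\p^j\zeta}{j!}=\frac{\p^jf}{j!}-\sum_{l=2}^j\frac{\mathcal F^{(l)}(\bD\zeta)}{l!}
\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}\Big[\frac{\p^{j_1}\bD\zeta}{j_1!},\dots,\frac{\p^{j_l}\bD\zeta}{j_l!}\Big].$$
We have $\|\eta^j\p^jf\|_\alpha\le C^jj!$ and $\|\mathcal F^{(l)}(\bD\zeta)\|_\alpha\le C^l\,l!$. Multiply the formula by $\eta^j=\eta^{j_1}\cdots\eta^{j_l}$, and apply \eqref{sch} to $w_j$. With \eqref{comm}, this yields
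\begin{equation}\label{rec}
m_j\le C^j+C(m_{j-1}+m_{j-2})+\sum_{l=2}^jC^l\sum_{\substack{j_1+\dots+j_l=j\\ j_i\ge1}}m_{j_1}\cdots m_{j_l}.
\end{equation}
For small $\eps>0$, the sums $S_J=\sum_{j=1}^Jm_j\eps^j$ therefore satisfy
$$S_J\le C_1\eps(1+S_{J-1})+\sum_{l\ge2}(CS_{J-1})^l,$$
with $C_1$ independent of $J$ and $\eps$. If $\eps$ is small enough, induction gives $S_J\le3C_1\eps$ for all $J$. Hence $|\p^j\varphi|\le C^{j+1}j!$ near $(\xi_0,t_0)$, which proves the first assertion.

Now make the assumption of Theorem \ref{A}(iii), and let $t\ge t_1$. If $h(z,t)=h(z,0)$ with $z\neq0$, then $z$ is a normal of $\K_0$ at a point of $\M_t\cap\M_0\subset\inte F_0\times\{0\}$. So $z$ is a positive multiple of $-e_{n+1}$. Thus $h$ is smooth at all other normals, by Lemma \ref{radii}. In addition, every point of $\Gamma_{t_0}$ is moving.

By compactness, we can cover $\mathbb S^n\setminus\{-e_{n+1}\}$ by finitely many charts $V_i$ of two kinds, valid on a common time interval $I\ni t_0$. Those of the first kind are the charts $(\xi,s)$ above, extended evenly in $s$. Those of the second kind are ordinary charts for \eqref{MA}; there we write $\zeta$ for $U$, put $\bD=(\p_t,D^2)$, and \eqref{sch} is classical. We choose them so that smaller charts $V_i'\Subset V_i$ still form a cover, including all of $\{s=0\}$.

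Two charts of the first kind differ by a rotation of $\R^n$. They are therefore related by $\tilde\xi=\tilde\xi(\xi)$, $\tilde s=c(\xi)^{\sigma/2}s$ and $\tilde\zeta=\zeta/c(\xi)$, with $\tilde\xi$ and $c>0$ smooth. The remaining overlaps stay away from $\{s=0\}$. Hence, for any function $w(z,t)$ which is homogeneous of degree one in $z$, its restrictions to the charts satisfy
$$\sum_i\|w\|_{2+\alpha;V_i\times I}\le C\sum_i\|w\|_{2+\alpha;V_i'\times I}.$$
Take $\p=\p_t$ and $\eta=\eta(t)\in C_c^\infty(I)$, equal to $1$ near $t_0$. Define $m_j$ as before, but summed over the $V_i\times I$. The only commutator in \eqref{comm} is now $j\eta^{j-1}\eta'\p_t^j\zeta$, and $\p_t^j\zeta$ is a component of $\p_t^{j-1}\bD\zeta$. So \eqref{comm} remains true. Applying \eqref{sch} to $w=\eta^j\p_t^jh$ in each chart and summing, we obtain \eqref{rec} again. Thus $|\p_t^j\varphi|\le C^{j+1}j!$ near $(\xi_0,t_0)$, and the second assertion follows.
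\end{proof}

\subsection{Dependence on the normal variable}
Let $\tau=s^2$ and $\mu=\tau^{2/\sigma}$. Let $\mathcal A$ be the class of functions of the form $\Phi(\xi,t,\tau,\mu)$, with $\Phi$ smooth near $(\xi_0,t_0,0,0)$.

\begin{lemma}\label{exp}
$\omega\in\mathcal A$ and $\zeta\in\varphi+\tau\mathcal A$.
\end{lemma}

\begin{proof}
Solving \eqref{eq} for $M_{nn}$ gives
\begin{equation}\label{ode}
s\omega_s+(1+b)\omega=H:=\frac{e^f}{(-\zeta_t)^q\det D^2_\xi\zeta}+\tau\,\big\langle(D^2_\xi\zeta)^{-1}D_\xi\omega,D_\xi\omega\big\rangle .
\end{equation}
Since $\omega$ is bounded, we have, suppressing $(\xi,t)$,
\begin{equation}\label{int}
\omega(s)=\int_0^1\lambda^bH(\lambda s)\,d\lambda,\qquad \zeta(s)=\varphi+\tau\int_0^1\lambda\,\omega(\lambda s)\,d\lambda .
\end{equation}
Let $\mathcal O_N$ be the class of functions all of whose derivatives in $(\xi,t)$, of order $\ge0$, are $O(s^N)$. The two integral operators in \eqref{int} preserve $\mathcal A$ and $\mathcal O_N$, and $f\in\mathcal A$. By \eqref{tang}, $\omega\in\mathcal O_0$. If $\omega\in\mathcal A+\mathcal O_N$, then \eqref{ode} and \eqref{int} show in turn that $\zeta$, $H$ and $\omega$ lie in $\mathcal A+\mathcal O_{N+2}$. So $\omega$ has an asymptotic expansion in the powers $\tau^i\mu^j$, with coefficients smooth in $(\xi,t)$. By Borel's lemma there is $\omega_0\in\mathcal A$ with $\omega-\omega_0\in\mathcal O_N$ for all $N$.

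From \eqref{ode} and $s\zeta_s=\tau\omega$, induction on $j$ shows that all the functions $(s\p_s)^j\p^\beta_{\xi,t}\omega$ are bounded. The same is true for $\omega_0$. By interpolation on dyadic intervals in $s$, every derivative of $\omega-\omega_0$ vanishes to infinite order at $s=0$. Hence $\omega-\omega_0$ is a smooth function of $(\xi,t,\tau)$, and $\omega\in\mathcal A$. The second claim follows from \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{unif}, $D^2_\xi\varphi\approx I$ and $-\varphi_t\approx1$. The point of $\Gamma_t$ with outer normal $(\xi,1)$ is
$$y_\Gamma(\xi,t)=(D_\xi\varphi,\ \varphi-\xi\cdot D_\xi\varphi).$$
So, near $y_0$, $\Gamma_t$ is the graph $y_n=-\varphi^*(y_1,\dots,y_{n-1},t)$, where $\varphi^*$ is the Legendre transform of $\varphi$ in $\xi$. Its speed is $-\varphi_t/|(\xi,1)|$. Parts (i) and (iii) now follow from \eqref{tang} and Lemma \ref{anal}.

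To prove (ii), note that $-r\zeta_r=\frac\sigma2\tau\omega$. By \eqref{Y} and Lemma \ref{exp}, the contact point $Y=(y,v)$ is given by
\begin{equation}\label{param}
y=y_\Gamma(\xi,t)+\tau Z,\qquad v=(\sigma/2)^b\,\omega\,\tau^{1+1/\sigma},
\end{equation}
where the components of $Z$ lie in $\mathcal A$. Since $y\cdot(\xi,1)=\zeta+\frac\sigma2\tau\omega$, we have
$$Z\cdot(\xi,1)=\tfrac{1+\sigma}2\,\omega>0\quad\text{at }s=0 .$$

We now treat $\tau$ and $\mu$ as independent variables. By (i), the signed distance to $\Gamma_t$ is smooth near $(y_0,t_0)$. Its value at $y_\Gamma+\tau Z$ equals $\tau\mathcal D$, with $\mathcal D(\xi,t,\tau,\mu)$ smooth and positive. At $(\xi_0,t_0,0,0)$, the vectors $\p_{\xi_i}y_\Gamma$ span the tangent space of $\Gamma_{t_0}$, and $Z$ is transversal to it. Hence
$$(\xi,t,\tau,\mu)\longmapsto\big(y_\Gamma+\tau Z,\ t,\ \mu\,\mathcal D^{2/\sigma}\big)$$
is a local diffeomorphism. If $d=\dist(y,F_t)>0$, the preimage of $(y,t,d^{2/\sigma})$ satisfies $\tau\mathcal D=d$, and therefore $\tau>0$ and $\mu=\tau^{2/\sigma}$. So \eqref{param} holds at this preimage. We obtain \eqref{form} by taking for $G$ the function $(\sigma/2)^b\omega\,\mathcal D^{-1-1/\sigma}$ composed with the inverse map.
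\end{proof}

\section{The waiting time}\label{s6}

For a smooth solution, the height function satisfies
\begin{equation}\label{v}
v_t=(\det D^2v)^p\,(1+|Dv|^2)^{-pk/2}.
\end{equation}
We compare barriers with smooth approximations of $\K_t$ and then pass to the limit. The approximations are taken from inside for lower barriers, and from outside for upper barriers.

\begin{proof}[Proof of Theorem \ref{B}]
(i) Let $\iota=1$ in the first case and $\iota=0$ in the second, and put $\gamma=(2+(n-1)\iota)/\sigma>1$. Assume that $y_0=0$ and $F_0\subset\{y_n\ge0\}$. If $\iota=1$, assume also that the enclosing ball lies in this half space. Write $y=(y',y_n)$.

Given $N>0$, for small $\delta$ we have $v_0\ge H:=N\delta^\gamma$ on $\{d_0=\delta\}$. On $\Omega=\{d_0\le\delta,\ y_n\le\delta\}$ we have $|y_n|\le\delta$ and $|y'|^2\le C_1\delta^\iota$. Let
$$w=\frac H{16}\Big(\frac{|y'|^2}{C_1\delta^\iota}+\frac{y_n^2}{\delta^2}-\frac{4y_n}\delta-8+\frac{9t}{t'}\Big)\quad\text{in }\Omega\times[0,t'].$$
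Then $w<H$ everywhere, and $w<0$ where $t=0$ or $y_n=\delta$. As $v$ is non-decreasing in $t$, we get $w<v$ on the parabolic boundary. For small $\delta$ we have $|Dw|\le1$ and $\det D^2w\ge cH^n\delta^{-\gamma\sigma}$. Since $np-1=p\sigma$, $w$ is a strict subsolution of \eqref{v} for $t'=CN^{-p\sigma}$, with $C$ independent of $N$ and $\delta$. Hence $v(0,t')\ge H/16>0$. Now let $N\to\infty$.

(ii), (iii) Suppose that $\overline B_\rho(y_1)\subset F_0$ with $\rho\ge0$. Put
$$W=(|y-y_1|-\rho)_+^\gamma,\qquad \gamma=\frac{n+1}\sigma\ \text{ if }\rho>0,\qquad \gamma=\frac{2n}\sigma\ \text{ if }\rho=0 .$$
A direct computation gives $(\det D^2W)^p\le CW$ in $\{W>0\}$. In case (ii), take a small interior ball touching $\Gamma_0$ at $y_0$. In case (iii), take $\rho=0$ and any $y_1\in F_0$.

In both cases there are a ball $B=B_{\rho'}(y_1)$ with $\rho'>\rho$ and a constant $A$ such that $v_0\le AW$ in $B$, and $v\le AW$ on $\p B$ for a short time. For the latter, note that $v_0$ is finite near $\overline B$, so $v$ stays bounded on $\overline B$ for a short time. If $t'$ is small, then $w=A(1+t/t')W$ is a strict supersolution of \eqref{v} in $\{W>0\}$ for $t\le t'$.

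A uniformly convex function cannot touch $w+\eps$ from below at a point of $\{W=0\}$. Indeed, $W$ vanishes on a ball if $\rho>0$, and $\gamma>2$ if $\rho=0$. The comparison therefore gives $v\le w$, and $\overline B_\rho(y_1)\subset F_t$ for $t\le t'$. In case (iii), $t'$ can be chosen independent of $y_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In case (b) we have $\sigma<2$ and $v_0\ge c\,d_0$ for some $c>0$. So in both cases Theorem \ref{B}(i) gives $\Gamma_t\cap\Gamma_0=\emptyset$ for $t>0$, and Theorem \ref{A} applies at every point of $\Gamma_t$.

Conditions (I1) and (I2) imply (a). Under (I3), each point of $\M_0$ outside the flat side lies on a sphere enclosing $\K_0$. By comparison with the shrinking sphere, it does not belong to $\K_t$ for any $t>0$. Hence the assumption of Theorem \ref{A}(iii) holds for every $t_1\in(0,T^*)$.
\end{proof}

\end{document}
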